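\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\SL}{{\rm SL}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\diff}{{\rm d}}
\newcommand{\ep}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\oK}{\mathcal{K}}
\newcommand{\oN}{\mathcal{N}}
\newcommand{\oF}{\mathcal{F}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
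\newcommand{\tr}{\mathsf{T}}

\title[Fourier decay for the density of states]{Fourier decay for the density of states of one-dimensional Anderson models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a discrete Schr\"odinger operator on $\Z$ whose potential is bounded and takes independent values with variances bounded away from zero. We show that the operator norm of $\E(e^{itH})$ decays like a power of $t$. In particular, the density of states of every Anderson model on $\Z$ with bounded non-constant disorder has power Fourier decay. This includes the Bernoulli model at every coupling, for which the density of states can be singular. The proof goes through the Fourier decay of Furstenberg measures, which we extend to matrices that are not identically distributed.
\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification 2020:} \texttt{47B80, 82B44, 60B20, 42A38}.

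\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \textit{Fourier transform} of a probability measure $m$ on $\R$ is
$$\widehat m(t):=\int_\R e^{itE}\,\diff m(E),\qquad t\in\R.$$
One calls $m$ a \textit{Rajchman measure} if $\widehat m(t)\to0$ as $|t|\to\infty$, and says that it has \textit{power Fourier decay} if $\widehat m(t)=O(|t|^{-\beta})$ for some $\beta>0$. Neither property follows from H\"older regularity, as the usual Cantor measure shows. Deciding which singular measures have them is an old problem, see the survey \cite{sahlsten}.

Products of random matrices in $\SL_2(\R)$ are a natural source of singular measures. Li \cite{li1} proved that the Furstenberg measure of a non-elementary random walk with an exponential moment is Rajchman, and Dinh--Kaufmann--Wu \cite{DKW} reached the same conclusion with only a second moment. Under an exponential moment, Li \cite{li2} also obtained power decay, building on the work of Bourgain--Dyatlov \cite{BD} on Patterson--Sullivan measures. All these proofs start from an invariance equation, which expresses the measure as an average of its own images.

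In the spectral theory of disordered systems, random matrix products give rise to another measure, the \textit{density of states}. Its Fourier transform is the averaged amplitude for a quantum particle to be found at its starting point at time $t$. This measure does not come with an invariance equation of the above kind, and it involves a different random walk at each energy. The purpose of this paper is to prove that it nevertheless has power Fourier decay.

\vskip5pt

Let $(V_x)_{x\in\Z}$ be real random variables and consider the operator on $\ell^2(\Z)$ given by
$$(H\psi)(x):=\psi(x+1)+\psi(x-1)+V_x\psi(x).$$
When the $V_x$ are independent and identically distributed, this is the \textit{Anderson model}. When they moreover take only two values $0$ and $\lambda$, it is the \textit{Anderson--Bernoulli model} at coupling $\lambda$. For a stationary potential, the density of states is the probability measure $\oN$ defined by
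$$\int_\R f\,\diff\oN=\E\lp\delta_0,f(H)\delta_0\rp,\qquad\text{so that}\qquad \widehat\oN(t)=\E\lp\delta_0,e^{itH}\delta_0\rp.$$

Our main result bounds the whole averaged propagator, and it does not require stationarity.

\begin{mainthm}\label{thm:A}
Let $V_*,v_*>0$. There are constants $C,\beta>0$, depending only on $V_*$ and $v_*$, with the following property. If the $V_x$ are independent, $|V_x|\le V_*$ and $\Var(V_x)\ge v_*$ for all $x\in\Z$, then
$$\big\|\E\big(e^{itH}\big)\big\|_{\ell^2(\Z)\to\ell^2(\Z)}\le C(1+|t|)^{-\beta}\quad\text{for all }t\in\R.$$
\end{mainthm}

The decay is produced entirely by the averaging. Indeed, $H$ almost surely has pure point spectrum \cite{CKM,GK2}, so each matrix coefficient of $e^{itH}$ is an almost periodic function of $t$.

\begin{corollary}\label{cor:dos}
Let $V_x=W_x+\omega_x$, where the $\omega_x$ are bounded, non-constant and i.i.d., and $(W_x)$ is a bounded stationary sequence independent of $(\omega_x)$, for instance $W_x=0$. Then:
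\begin{enumerate}
\item the density of states $\oN$ has power Fourier decay, and in particular it is a Rajchman measure;
\item almost surely, every eigenvalue of $H$ is a normal number in every base.
\end{enumerate}
\end{corollary}

Let us compare this with what is known for the Anderson model. Le Page \cite{lepage} proved that the distribution function of $\oN$ is H\"older continuous, see also \cite{CKM,SVW}. Power Fourier decay is a strictly stronger property. Smoothness of $\oN$, hence Fourier decay, is known when the law of $V_0$ is itself sufficiently regular \cite{ST,CK}. Bourgain obtained it for the Bernoulli model at certain small algebraic couplings, away from the centre and the edges of the spectrum \cite{bourgain14}. At large coupling, the density of states of the Bernoulli model is singular continuous \cite{CKM,MM}, and to our knowledge it was not known to be Rajchman. The closest result we know of for a singular density of states is due to Leclerc \cite{leclerc}. It concerns the Fibonacci Hamiltonian at small coupling, where $\oN$ is derived from an equilibrium state of the trace map. For other recent progress on the fine spectral properties of the Bernoulli model, see Han \cite{han}.

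The form of Theorem \ref{thm:A} cannot be improved in general. For the Bernoulli model, the H\"older exponent of $\oN$ is $O(1/\log\lambda)$ as $\lambda\to\infty$ by an argument of Halperin \cite{ST}, so the same is true of $\beta$. Some size condition on the potential is also necessary: Proposition \ref{prop:heavy} below gives an unbounded i.i.d.\ potential for which $\oN$ is not Rajchman. We do not determine the optimal moment condition, and our exponent $\beta$ is not explicit.

\vskip5pt

Theorem \ref{thm:A} relies on a result about Furstenberg measures. Put $G:=\SL_2(\R)$ and let $\P^1$ be the real projective line. The following condition is a variant of the one used by Gorodetski--Kleptsyn \cite{GK1}.

\begin{definition}\label{def:adm}\rm
A set $\oK$ of probability measures on $G$ is \textit{admissible} if it is weakly compact, its elements are supported by a common compact set, and there is $r\ge1$ with the following property. For $\mu_1,\dots,\mu_r\in\oK$, there are no probability measures $\nu,\nu'$ on $\P^1$ such that $g_*\nu=\nu'$ for $\mu_r*\cdots*\mu_1$-almost every $g$.
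\end{definition}

Given an orthonormal basis $(w,w')$ of $\R^2$, consider the affine coordinate $Z(y):=\lp w',y\rp/\lp w,y\rp$ on $\P^1$. We set $e^{i\xi Z(y)}:=0$ when $\lp w,y\rp=0$.

\begin{mainthm}\label{thm:B}
Let $\oK$ be admissible. There are $C,K_0,\beta_1>0$ such that, for all independent random matrices $g_1,g_2,\dots$ with laws in $\oK$, every coordinate $Z$ as above and every unit vector $u$,
$$\big|\E\,e^{i\xi Z(g_1\cdots g_mu)}\big|\le C|\xi|^{-\beta_1}\quad\text{whenever}\quad |\xi|\ge2\ \text{ and }\ m\ge K_0\log|\xi|.$$
\end{mainthm}

For identically distributed matrices, this is essentially contained in Li's theorem \cite{li2}, and our proof follows the method of \cite{BD,li2}. We need the above version because the laws vary with the site and the constants have to be uniform in the energy.

\vskip5pt

Here is the idea behind Theorem \ref{thm:A}. Up to a small error, $\delta_0$ is a combination of eigenfunctions localized near the origin. We cut the line at a site $N$ where such an eigenfunction $\psi$ has size $|\psi(N)|\approx t^{-0.4}$, and we freeze the potential to the left of the cut. Reconnecting the right half-line moves the eigenvalue by
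$$\psi(N)^2\,X+o(1/t).$$
Here $X$ is a M\"obius image of a point distributed essentially according to the Furstenberg measure at the \textit{unperturbed} energy. That energy is determined by the frozen sites, so it is independent of the matrices that define $X$. The size of $\psi(N)$ is small enough for this first order expansion to be accurate at time $t$, and large enough for the frequency $t\psi(N)^2$ to be a positive power of $t$. Theorem \ref{thm:B} then gives the cancellation. A link between the regularity of Furstenberg measures and that of $\oN$ was exploited earlier by Bourgain \cite{bourgain12}, at small coupling.

\vskip5pt

Section \ref{sec:prelim} collects large deviation estimates and recalls Bourgain's sum-product theorem, which is the only deep result that we use without proof. Theorem \ref{thm:B} is proved in Section \ref{sec:furst}. Section \ref{sec:eigen} describes the eigenfunctions of $H$ in a finite interval, and Section \ref{sec:main} contains the proof of Theorem \ref{thm:A}.

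\medskip

\noindent\textbf{Notations:} We write $\bP$ and $\E$ for probability and expectation. The letters $C$ and $c$ denote positive constants which may change from line to line. A non-zero vector of $\R^2$ and its class in $\P^1$ are denoted by the same symbol, and $d(x,y):=|\det(x,y)|/(\|x\|\|y\|)$ is the distance on $\P^1$. The transpose of $g$ is $g^\tr$, and $[a,b]$ stands for an interval of integers when it indexes sites.

\section{Preliminary results}\label{sec:prelim}

In this section and the next one, $\oK$ is a fixed admissible set. Choose $\gamma_1\ge1$ such that $\log\|g\|\le\gamma_1$ on the support of every element of $\oK$. A \textit{$\oK$-product of length $n$} is a product $S$ of $n$ independent random matrices with laws in $\oK$. We put
$$L(S):=\E\log\|S\|\in[0,\gamma_1n].$$
This quantity is subadditive. Since $\|g^{-1}\|=\|g\|$, it changes by at most $\gamma_1$ when a factor is added or removed at either end.

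We have $g^\tr=\Theta g^{-1}\Theta^{-1}$, where $\Theta$ is the rotation by $\pi/2$. Hence the image of $\oK$ under transposition is admissible, and we choose all constants so that they work for both sets. By Cartan's decomposition, every $g\in G$ can be written as
\begin{equation}\label{eq:cartan}
g=\|g\|\,pq^\tr+R,\qquad\text{with $p,q$ unit vectors and }\|R\|=\|g\|^{-1}.
\end{equation}

The results of the first two subsections are known in essence, see \cite{GK1,GKM}. We include short proofs of the uniform statements that we need. The use of a spectral gap in $L^2$ goes back to Furstenberg, see also \cite{SVW}.

\subsection{Growth and absence of atoms}

Let $\pi$ be one of the following two orthogonal representations of $G$. The first acts on $L^2(\P^1)$, taken with the rotation invariant probability measure, by $\pi(g)f(x):=f(g^{-1}x)\|x\|/\|g^{-1}x\|$. The second acts on $\ell^2(\P^1)$, taken with the counting measure, by $\pi(g)f:=f\circ g^{-1}$. In both cases, a unit vector $f$ defines a probability measure $\nu_f$ with density $f^2$, and $\nu_{\pi(g)f}=g_*\nu_f$.

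\begin{lemma}\label{lem:gap}
There is $0<\rho<1$ such that $\E\lp\pi(h)f,\pi(h')f\rp\le\rho\|f\|^2$ for all $f$, whenever $h,h'$ are independent copies of a $\oK$-product of length $r$.
\end{lemma}

\begin{proof}
Otherwise, there are unit vectors $f_j$ and $\oK$-products $h_j$ of length $r$ with $\E\|\pi(h_j)f_j-\pi(h_j')f_j\|^2\to0$. Therefore the total variation distance between $(h_j)_*\nu_{f_j}$ and $(h'_j)_*\nu_{f_j}$ tends to zero in mean. Along a subsequence, $\nu_{f_j}$ converges weakly to some $\nu$ and $h_j$ converges in law to a $\oK$-product $h$. For $\varphi$ continuous on $\P^1$, the functions $g\mapsto\int\varphi\circ g\,\diff\nu_{f_j}$ converge uniformly on compact sets. It follows that $\int\varphi\circ h\,\diff\nu$ is almost surely constant. So $h_*\nu$ is almost surely constant, which contradicts Definition \ref{def:adm}.
\end{proof}

\begin{lemma}\label{lem:growth}
\begin{enumerate}
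\item There are $0<\gamma_0\le1$ and $C>0$ such that $L(S)\ge\gamma_0n-C$ for every $\oK$-product $S$ of length $n$.
\item For every $\eta>0$ there are $\ell_0\ge1$ and $\delta>0$ such that $\bP(d(Sx,y)\le\delta)\le\eta$ for all $x,y\in\P^1$ and every $\oK$-product $S$ of length at least $\ell_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $L^2(\P^1)$, Lemma \ref{lem:gap} says that $\|\E\pi(h)\|\le\sqrt\rho$. By independence,
$$\E\|S\|^{-1}\le\E\lp\pi(S)\mathbf 1,\mathbf 1\rp\le\rho^{\lfloor n/r\rfloor/2},$$
and we conclude by Jensen's inequality.

(2) For a random point $X$ of $\P^1$, define $f_X\in\ell^2(\P^1)$ by $f_X(y):=\bP(X=y)$. If $h$ is a $\oK$-product of length $r$ independent of $X$, and $(h',X')$ is an independent copy of $(h,X)$, then
$$\|f_{hX}\|^2=\bP(hX=h'X')=\E\lp\pi(h)f_X,\pi(h')f_X\rp\le\rho\|f_X\|^2.$$
So $\bP(Sx=y)\le\rho^{j/2}$ when $S$ has length $jr$. Take $\ell_0:=jr$ with $\rho^{j/2}<\eta$. If no $\delta$ worked for the length $\ell_0$, compactness of $\oK$ and $\P^1$ would give $S,x,y$ with $\bP(Sx=y)\ge\eta$, a contradiction. For longer products, we condition on all factors but the $\ell_0$ leftmost ones.
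\end{proof}

\subsection{Large deviation estimates}

\begin{proposition}\label{prop:LD}
For every $\ep>0$ there are $C,c>0$ and $\ell\ge1$ such that the following holds for every $\oK$-product $S$ of length $n$.
\begin{enumerate}
\item For all unit vectors $u,w$, with probability at least $1-Ce^{-cn}$, the three numbers $\log\|S\|$, $\log\|Su\|$ and $\log|\lp w,Su\rp|$ are within $\ep n$ of $L(S)$.
\item If $S$ is cut into consecutive blocks $S_j$ of length $\ell$, with fewer than $\ell$ factors left over at each end, then $|L(S)-\sum_jL(S_j)|\le\ep n+C$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to obtain these estimates with a fixed multiple of $\ep$ in place of $\ep$. We can assume that $\ep$ is small and $n$ is large.

Let $S'$ be a $\oK$-product of length $\ell\ge\ell_0$ and let $(e_1,e_2)$ be the standard basis. We have
$$\|S'u\|\ge|\lp S'^\tr e_i,u\rp|=\|S'^\tr e_i\|\,d(S'^\tr e_i,u^\perp).$$
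By Lemma \ref{lem:growth}-(2), $\|S'u\|\ge\delta\|S'\|/2$ with probability at least $1-2\eta$. Hence
$$0\le L(S')-\E\log\|S'u\|\le\log(2/\delta)+4\eta\gamma_1\ell\le\ep\ell$$
for all $S'$ and $u$, provided that we choose $\eta$ small and then $\ell$ large.

Cut $S$ as in (2). Up to an error of at most $2\gamma_1\ell$, the number $\log\|Su\|$ is the sum of the increments of the logarithm of the norm along the blocks. These increments are bounded, and their conditional expectations are within $\ep\ell$ of $L(S_j)$. Azuma's inequality shows that $|\log\|Su\|-\sum_jL(S_j)|\le3\ep n$ with probability at least $1-Ce^{-cn}$. Using $u=e_1,e_2$, we get the same estimate for $\log\|S\|$, with $4\ep n$. Taking expectations gives (2), and then (1) for the first two numbers.

Finally, \eqref{eq:cartan} gives $\|S\|\,|\lp q,u\rp|\ge\|Su\|-1$ and $\|S\|\,|\lp w,p\rp|\ge\|S^\tr w\|-1$. When these lower bounds are positive, we get
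$$\|S\|\ge|\lp w,Su\rp|\ge\frac{(\|S^\tr w\|-1)(\|Su\|-1)}{\|S\|}-1.$$
The estimate for the third number follows from those for $\|S\|$, $\|Su\|$ and $\|S^\tr w\|$, because $L(S)\ge\gamma_0n-C$.
\end{proof}

\begin{corollary}\label{cor:holder}
There are $C,\kappa>0$ such that $\bP(d(Sx,y)\le s)\le Cs^\kappa$ for every $\oK$-product $S$ of length $n$, all $x,y\in\P^1$ and all $s\ge e^{-n}$.
\end{corollary}

\begin{proof}
We can assume that $m:=\lfloor\log(1/s)\rfloor\ge1$. As $m\le n$, we can condition on all factors but the $m$ leftmost ones, and assume that $S$ has length $m$. If $x$ and $w\perp y$ are unit vectors, then $d(Sx,y)=|\lp w,Sx\rp|/\|Sx\|$. By Proposition \ref{prop:LD} with $\ep=1/4$, this is at least $e^{-m/2}>s$ with probability at least $1-Ce^{-cm}$.
\end{proof}

\subsection{Multiplicative convolutions}

We use Bourgain's theorem \cite{bourgain10} in the following form, which is a special case of \cite[Proposition 3.2]{BD}.

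\begin{theorem}\label{thm:bourgain}
For every $\alpha>0$ there are an integer $k\ge1$ and $\beta_0>0$ with the following property. Let $C_0\ge2$ and $|\eta|\ge1$. Let $m_1,\dots,m_k$ be positive measures on $[1,2]$ of mass at most one such that $m_j([y-s,y+s])\le C_0s^\alpha$ for all $y\in\R$ and $s\ge(C_0|\eta|)^{-1}$. Then
$$\Big|\int e^{i\eta y_1\cdots y_k}\,\diff m_1(y_1)\cdots\diff m_k(y_k)\Big|\le C_1|\eta|^{-\beta_0},$$
where $C_1$ depends only on $\alpha$ and $C_0$.
\end{theorem}

\section{Fourier decay for Furstenberg measures}\label{sec:furst}

We first check that matrix coefficients satisfy the hypothesis of Theorem \ref{thm:bourgain}.

\begin{lemma}\label{lem:nonconc}
There is $C>0$ such that, for every $\oK$-product $S$ of length $n\ge2$, all unit vectors $u,w$ and every real interval $I$ of length $s\in[e^{-n},1]$,
$$\bP\big(\log|\lp w,Su\rp|\in I\big)\le Cs^{\kappa/4}.$$
\end{lemma}

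\begin{proof}
Write $S=S'S''$, where both factors have length at least $\lfloor n/2\rfloor$. Put $y:=S'^\tr w$ and $z:=S''u$, so that $\lp w,Su\rp=\lp y,z\rp$. Let $y'$ be a copy of $y$ independent of $(y,z)$. By the Cauchy--Schwarz inequality, the square of our probability is at most the probability that $\log|\lp y,z\rp|$ and $\log|\lp y',z\rp|$ both lie in $I$. In that case
\begin{equation}\label{eq:Q}
\big|\log|Q(z)|\big|\le s,\qquad\text{where}\quad Q(z):=\lp y,z\rp/\lp y',z\rp.
\end{equation}
If two directions $z_1,z_2$ satisfy \eqref{eq:Q} and $Q(z_1),Q(z_2)$ have the same sign, then
$$e^{2s}-1\ge\Big|\frac{Q(z_2)}{Q(z_1)}-1\Big|=\frac{|\det(y,y')\det(z_1,z_2)|}{|\lp y,z_1\rp\lp y',z_2\rp|}\ge d(y,y')\,d(z_1,z_2).$$
By Corollary \ref{cor:holder}, $d(y,y')>3\sqrt s$ outside an event of probability $Cs^{\kappa/2}$. For such $y,y'$, condition \eqref{eq:Q} confines $z$ to two sets of diameter $C\sqrt s$. By the same corollary, this has probability at most $Cs^{\kappa/2}$.
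\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We prove the theorem with $K_0:=2/\gamma_0$, and we can assume that $|\xi|$ is large. Let $k$ and $\beta_0$ be given by Theorem \ref{thm:bourgain} for $\alpha=\kappa/4$. Put
$$\tau:=\log|\xi|,\qquad n:=\Big\lfloor\frac{\tau}{4\gamma_1(2k+1)}\Big\rfloor,\qquad\theta:=\gamma_0/4.$$

\noindent\textbf{Step 1. Choice of the blocks.} Write
$$g_1\cdots g_m=TT',\qquad T=A_0B_1A_1\cdots B_kA_k,$$
where the block $A_0$ has length $n_0\ge n$ and the other $2k$ blocks of $T$ have length $n$. Let $F(n_0)$ be the sum of $L(\cdot)$ over the $2k+1$ blocks. We have $F(n)\le\tau/4$ and $F(n_0)\ge\gamma_0n_0-C$. Moreover, $F$ changes by at most $(4k+1)\gamma_1$ when $n_0$ increases by one. So we can fix $n_0\le\tau/\gamma_0$ such that
\begin{equation}\label{eq:F}
2F(n_0)=\tau-\theta n+O(1).
\end{equation}
Since $m\ge2\tau/\gamma_0$, the length of $T'$ is at least $n$.

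Let $x:=T'u/\|T'u\|$ and let $y$ be a copy of $x$ independent of $(T,x)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\big|\E\,e^{i\xi Z(Tx)}\big|^2\le\E\Big(e^{i\xi Z(Tx)}\,\overline{e^{i\xi Z(Ty)}}\Big).
\end{equation}
As $\det T=1$, when the denominators do not vanish we have
\begin{equation}\label{eq:diff}
Z(Tx)-Z(Ty)=\pm\frac{\det(x,y)}{\lp w,Tx\rp\lp w,Ty\rp},
\end{equation}
with a sign depending only on $(w,w')$.

\medskip

\noindent\textbf{Step 2. Factorization of the phase.} Write $A_j=\lambda_jp_jq_j^\tr+R_j$ as in \eqref{eq:cartan}, with $\lambda_j=\|A_j\|$. For a small $\ep>0$, consider the following events.
\begin{itemize}
\item[$\Omega_0$:] $|\log\lambda_j-L(A_j)|\le\ep n$ for $0\le j\le k$, and the numbers $|\lp w,p_0\rp|$, $|\lp q_k,x\rp|$, $|\lp q_k,y\rp|$, $|\det(x,y)|$ are at least $e^{-\ep n}$.
\item[$\Omega_j$:] $\log\|B_j\|$ and $\log|\lp q_{j-1},B_jp_j\rp|$ are within $\ep n$ of $L(B_j)$, for $1\le j\le k$.
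\end{itemize}
Their intersection $\Omega$ has probability at least $1-Ce^{-cn}$. This follows from Proposition \ref{prop:LD} and Corollary \ref{cor:holder}, using that $n_0=O(n)$ and $\lambda_0|\lp w,p_0\rp|\ge\|A_0^\tr w\|-1$. Below, the constants implicit in $O(\ep n)$ depend only on $k$.

Expand $\lp w,Tx\rp$ by using the decomposition of the $A_j$. The term that contains no $R_j$ is
$$\lambda_0\cdots\lambda_k\,\lp w,p_0\rp\lp q_k,x\rp\prod_{j=1}^k\lp q_{j-1},B_jp_j\rp.$$
On $\Omega$, its modulus is $e^{F(n_0)+O(\ep n)}$. Each of the other terms is at most $e^{F(n_0)-2\gamma_0n+O(\ep n)}$, because $\|R_j\|=\lambda_j\cdot\lambda_j^{-2}$ and $\lambda_j\ge e^{\gamma_0n-O(\ep n)}$. The same holds for $y$. Define
$$\zeta_j:=\lp q_{j-1},B_jp_j\rp^{-2},\qquad\Phi:=\frac{\pm\xi\det(x,y)}{\lambda_0^2\cdots\lambda_k^2\,\lp w,p_0\rp^2\lp q_k,x\rp\lp q_k,y\rp}.$$
By \eqref{eq:F} and \eqref{eq:diff}, we can fix $\ep$ so small that, on $\Omega$,
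\begin{equation}\label{eq:size}
e^{3\theta n/4}\le|\Phi\zeta_1\cdots\zeta_k|\le e^{3\theta n/2}
\end{equation}
and $\xi(Z(Tx)-Z(Ty))=\Phi\zeta_1\cdots\zeta_k\,(1+O(e^{-\gamma_0n}))$. Since $\theta=\gamma_0/4$, the right-hand side of \eqref{eq:CS} equals
$$\E\big(\mathbf 1_\Omega\,e^{i\Phi\zeta_1\cdots\zeta_k}\big)+O(e^{-cn}).$$

\noindent\textbf{Step 3. Cancellation.} Condition on $A_0,\dots,A_k,x,y$, and assume that $\Omega_0$ holds. Then $\Phi$ is fixed, while $\zeta_j$ and $\Omega_j$ depend only on $B_j$. Split $\Omega_j$ according to the integer $i_j$ such that $2^{i_j}\le\zeta_j<2^{i_j+1}$. It takes $O(n)$ values.

For a given $(i_1,\dots,i_k)$, let $m_j$ be the law of $2^{-i_j}\zeta_j$ restricted to the corresponding part of $\Omega_j$. This is a measure on $[1,2]$ of mass at most one. By Lemma \ref{lem:nonconc}, it gives mass at most $Cs^{\kappa/4}$ to intervals of radius $s\ge e^{-n}$. The contribution of $(i_1,\dots,i_k)$ is the integral in Theorem \ref{thm:bourgain} with $\eta:=2^{i_1+\cdots+i_k}\Phi$. If no $m_j$ vanishes, then $e^{\theta n/2}\le|\eta|\le e^n$ by \eqref{eq:size}. So the conditional expectation is at most $Cn^ke^{-\beta_0\theta n/2}$ in modulus. As $n$ is comparable to $\log|\xi|$, the theorem follows.
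\end{proof}

\section{Eigenfunctions in a finite interval}\label{sec:eigen}

\noindent\textbf{Standing assumption:} Until the end of Subsection \ref{subsec:key}, the potential is as in Theorem \ref{thm:A}, and constants are allowed to depend on $V_*$ and $v_*$.

\subsection{Transfer matrices}

For $I=[a,b]$, let $H_I$ be the restriction of $H$ to $\ell^2(I)$. Its eigenvalues are simple and lie in $\Sigma:=[-V_*-2,V_*+2]$. For $E$ in $J:=[-V_*-3,V_*+3]$, put
$$g_x(E):=\begin{pmatrix}E-V_x&-1\\1&0\end{pmatrix},\qquad S_I(E):=g_b(E)\cdots g_a(E),\qquad L_I(E):=\E\log\|S_I(E)\|.$$
Let $P_I(E):=\det(E-H_I)$, with $P_\varnothing:=1$. The three-term recurrence for these determinants gives
\begin{equation}\label{eq:det}
P_I=\lp e_1,S_Ie_1\rp\qquad\text{and}\qquad g_a\cdots g_b\,e_1=\big(P_{[a,b]},P_{[a+1,b]}\big).
\end{equation}
The product $g_a\cdots g_b$ is conjugate to $S_I^\tr$ by ${\rm diag}(1,-1)$, so it has the same norm as $S_I$.

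\begin{lemma}\label{lem:adm}
The set $\oK$ of all laws of matrices $\left(\begin{smallmatrix}U&-1\\1&0\end{smallmatrix}\right)$ with $|U|\le2V_*+3$ and $\Var(U)\ge v_*$ is admissible.
\end{lemma}

\begin{proof}
Compactness is clear, and we check the last condition with $r=2$. These matrices act on $\R\cup\{\infty\}$ by $z\mapsto U-1/z$. Suppose that $(g_2g_1)_*\nu=\nu'$ almost surely. By continuity, this holds for all $g_1,g_2$ in the supports of their laws. Comparing two values of $g_2$, we see that $\nu'$ is invariant under a non-trivial translation, so it is the Dirac mass at $\infty$. Then $(g_1)_*\nu$ is the Dirac mass at $0$ for every $g_1$. Comparing two values of $g_1$, we find that this mass is also invariant under a non-trivial translation, which is absurd.
\end{proof}

So the results of Sections \ref{sec:prelim} and \ref{sec:furst} apply to the matrices $g_x(E)$, uniformly in $E\in J$. In particular,
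\begin{equation}\label{eq:Lbounds}
\gamma_0|I|-C\le L_I(E)\le\gamma_1|I|.
\end{equation}
For every $\ep>0$, there are $C_\ep,\delta_\ep>0$ such that
\begin{align}
|L_{I\cup I'}(E)-L_I(E)-L_{I'}(E)|&\le\ep|I\cup I'|+C_\ep&&\text{for disjoint adjacent intervals }I,I',\label{eq:add}\\
|L_I(E)-L_I(E')|&\le\ep|I|+C_\ep&&\text{for }|E-E'|\le\delta_\ep.\label{eq:equi}
\end{align}
Both follow from Proposition \ref{prop:LD}-(2). For \eqref{eq:add}, we place an endpoint of a block at the junction of $I$ and $I'$. For \eqref{eq:equi}, we use that the logarithm of the norm of a block of length $\ell$ is Lipschitz in $E$, with a constant depending only on $\ell$.

The upper bound in Proposition \ref{prop:LD} holds for all energies simultaneously.

\begin{lemma}\label{lem:upper}
For all $K\ge1$ and $\ep>0$ there are $C,c>0$ with the following property. If $\Lambda$ is an interval with at most $3Kn$ sites, then with probability at least $1-Ce^{-cn}$,
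$$|P_I(E)|\le\|S_I(E)\|\le e^{L_I(E)+\ep n}\quad\text{for all intervals }I\subset\Lambda\text{ and all }E\in J.$$
This event depends only on the potential in $\Lambda$.
\end{lemma}

\begin{proof}
Take $\ell$ from Proposition \ref{prop:LD} for $\ep/(12K)$, and partition $\Z$ into intervals $I_j$ of length $\ell$. Then
$$\log\|S_I(E)\|\le2\gamma_1\ell+\sum_{I_j\subset I}\log\|S_{I_j}(E)\|.$$
For fixed $I$ and $E$, the summands are bounded and independent. By Hoeffding's inequality, the sum exceeds its mean by $\ep n/4$ with probability at most $e^{-cn}$. We take a union bound over the $O(n^2)$ intervals $I$ and over a finite net of $J$. The net can be chosen independently of $n$ so that passing from any $E$ to the nearest point of the net changes the centred sum by at most $\ep n/4$. Finally, Proposition \ref{prop:LD}-(2) bounds the mean by $L_I(E)+\ep n/4+C$.
\end{proof}

\subsection{Boundary values and separation of eigenvalues}

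We need two-sided estimates for the eigenfunctions that are not too small at the origin. The first two steps of the next proof adapt the localization argument of Jitomirskaya--Zhu \cite{JZ}. The third one is a Wronskian estimate in the spirit of Kirsch--Simon \cite{KS}. It is important that $C_*$ does not depend on $K$.

\begin{proposition}\label{prop:eigen}
There is $C_*\ge1$ such that, for every $K\ge3$, there are $C,c>0$ with the following property. Let $\Lambda=[-M_1,M_2]$ with $3n\le M_1,M_2\le Kn$. With probability at least $1-Ce^{-cn}$, every normalized eigenfunction $\psi$ of $H_\Lambda$ with $|\psi(0)|\ge e^{-\gamma_0n/4}$, and its eigenvalue $E$, satisfy:
\begin{enumerate}
\item $\big|\log|\psi(M_2)|+L_{[1,M_2]}(E)\big|\le C_*n$ and $\big|\log|\psi(-M_1)|+L_{[-M_1,-1]}(E)\big|\le C_*n$;
\item all other eigenvalues of $H_\Lambda$ are at distance at least $e^{-C_*n}$ from $E$.
\end{enumerate}
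\end{proposition}

\begin{proof}
We take $\ep>0$ small in terms of $K$, and $n$ large in terms of $\ep$. The constants implicit in $O(\ep n)$ may depend on $K$, but not on $\ep$. We work on the event of Lemma \ref{lem:upper}. Put
$$I_0:=[-n,n],\qquad I_+:=[n+1,M_2],\qquad I_-:=[-M_1,-n-1].$$

\noindent\textbf{Step 1. The eigenvalue is close to a zero of $P_{I_0}$.} Consider the random set
$$\mathcal E:=\big\{E\in J:\ |P_{I_0}(E)|<e^{L_{I_0}(E)-\gamma_0n/4}\big\}.$$
By \eqref{eq:det}, Proposition \ref{prop:LD} and Fubini's theorem, its expected Lebesgue measure is at most $Ce^{-2c_1n}$, for some $c_1>0$ independent of $K$ and $\ep$. After discarding an event of probability $Ce^{-c_1n}$, we can assume that the measure of $\mathcal E$ is less than $s:=e^{-c_1n}$.

Let $(E,\psi)$ be as in the statement. Cramer's rule on $I_0$ gives
$$P_{I_0}(E)\psi(0)=P_{[-n,-1]}(E)\psi(n+1)+P_{[1,n]}(E)\psi(-n-1).$$
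By Lemma \ref{lem:upper}, \eqref{eq:Lbounds} and \eqref{eq:add}, the right-hand side is at most $e^{L_{I_0}(E)-\gamma_0n+O(\ep n)}$ in modulus. Therefore $|P_{I_0}(E)|\le e^{L_{I_0}(E)-\gamma_0n/2}$.

Suppose that $P_{I_0}$ has no zero in $[E-s,E+s]$. As all its zeros are real, $\log|P_{I_0}|$ is concave on this interval. Hence $|P_{I_0}|\le|P_{I_0}(E)|$ on one of its two halves. By \eqref{eq:equi}, that half is contained in $\mathcal E$, which is impossible. So $E$ is within $s$ of a zero of $P_{I_0}$.

\medskip

\noindent\textbf{Step 2. Decay outside $I_0$.} The $2n+1$ zeros $E^*$ of $P_{I_0}$ are independent of the potential on $I_\pm$. By Proposition \ref{prop:LD}, after discarding an event of probability $Ce^{-cn}$, all of them satisfy
$$|P_{I_\pm}(E^*)|\ge e^{L_{I_\pm}(E^*)-\ep n}.$$
We have $P'_{[a,b]}=\sum_{x=a}^bP_{[a,x-1]}P_{[x+1,b]}$. So Lemma \ref{lem:upper}, \eqref{eq:add} and \eqref{eq:equi} show that $|P'_{I_\pm}|\le e^{L_{I_\pm}(E^*)+O(\ep n)}$ within distance $2s$ of $E^*$. If $\ep$ is small compared with $c_1$, we deduce that
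$$|P_{I_\pm}(E')|\ge e^{L_{I_\pm}(E')-O(\ep n)}\qquad\text{for }|E'-E^*|\le2s.$$

Let $\widetilde\psi$ be any normalized eigenfunction of $H_\Lambda$ whose eigenvalue $E'$ is within $2s$ of some $E^*$. The boundary condition gives
\begin{equation}\label{eq:dirichlet}
\widetilde\psi(x)=P_{[x+1,M_2]}(E')\,\widetilde\psi(M_2)\qquad\text{for }x\in\Lambda.
\end{equation}
Thus, for $n\le x\le M_2$,
\begin{equation}\label{eq:decay}
|\widetilde\psi(x)|=|\widetilde\psi(n)|\,\frac{|P_{[x+1,M_2]}(E')|}{|P_{I_+}(E')|}\le e^{-L_{[n+1,x]}(E')+O(\ep n)}.
\end{equation}
The symmetric estimate holds on the left. By Step 1, this applies to $\psi$ and gives $|\psi(M_2)|\le e^{-L_{[1,M_2]}(E)+(\gamma_1+1)n}$. On the other hand, \eqref{eq:dirichlet} at $x=0$ and Lemma \ref{lem:upper} give $|\psi(M_2)|\ge e^{-L_{[1,M_2]}(E)-n}$. The left endpoint is treated in the same way, and (1) follows.

\medskip

\noindent\textbf{Step 3. Separation.} Let $\widetilde\psi$ be a normalized real eigenfunction with eigenvalue $E'\ne E$ and $|E'-E|\le s$. We also take $\psi$ real. By \eqref{eq:decay} and \eqref{eq:Lbounds}, both functions are bounded by $e^{-\gamma_0n/2}$ outside $[-2n,2n]$. Put
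$$\alpha:=\widetilde\psi(0)/\psi(0),\qquad\phi:=\widetilde\psi-\alpha\psi.$$
Then $|\alpha|\le e^{\gamma_0n/4}$ and $\lp\phi,\widetilde\psi\rp=1$. The sites outside $[-2n,2n]$ contribute at most $4Kn\,e^{-3\gamma_0n/4}\le1/2$ to this scalar product. Hence
\begin{equation}\label{eq:philarge}
\max_{|x|\le2n}|\phi(x)|\ge\frac1{2(4n+1)}.
\end{equation}
The eigenvalue equations give the Wronskian identity
$$\psi(0)\widetilde\psi(1)-\psi(1)\widetilde\psi(0)=(E'-E)\sum_{x\le0}\psi(x)\widetilde\psi(x).$$
So $\phi(0)=0$ and $|\phi(1)|\le e^{\gamma_0n/4}|E'-E|$. Moreover, $(H_\Lambda-E')\phi=\alpha(E'-E)\psi$. Iterating this recurrence from the sites $0$ and $1$, we get $|\phi(x)|\le e^{C_2n}|E'-E|$ for $|x|\le2n$, with $C_2$ independent of $K$. Together with \eqref{eq:philarge}, this proves (2) for any $C_*\ge\max(C_2+1,c_1)$.
\end{proof}

\section{Decay of the averaged propagator}\label{sec:main}

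We first deduce Theorem \ref{thm:A} from an estimate in an interval of length comparable to $\log t$. That estimate is the heart of the paper, and it is proved in Subsection \ref{subsec:key}.

By taking adjoints, it is enough to consider $t>0$, and we can assume that $t$ is large. Put
\begin{equation}\label{eq:scales}
n:=\Big\lfloor\frac{\gamma_0\log t}{100\,\gamma_1C_*}\Big\rfloor,\qquad M:=\Big\lceil\frac{5\log t}{\gamma_0}\Big\rceil,\qquad\Lambda:=[-M,M].
\end{equation}
Then $e^{C_*n}\le t^{0.01}$ and $3n\le M\le Kn$ for a constant $K$ independent of $t$. In particular, quantities of size $e^{-cn}$ are bounded by negative powers of $t$, and powers of $M$ are negligible compared with them.

\begin{proposition}\label{prop:key}
There are $C,c>0$ such that $\|\E(e^{itH_\Lambda}\delta_0)\|\le Ct^{-c}$.
\end{proposition}

\subsection{The proofs of Theorem \ref{thm:A} and Corollary \ref{cor:dos}}

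\begin{proof}[Proof of Theorem \ref{thm:A}]
For $x\in\Z$, let $\Lambda_x:=x+\Lambda$ and $H_x:=H_{\Lambda_x}$. The hypotheses are invariant under translation, so Propositions \ref{prop:eigen} and \ref{prop:key} apply to $\Lambda_x$. If vectors $v_x$ are supported by $\Lambda_x$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:overlap}
\Big\|\sum_xf(x)v_x\Big\|^2\le(2M+1)\sum_x|f(x)|^2\|v_x\|^2.
\end{equation}

On the event of Proposition \ref{prop:eigen} for $\Lambda_x$, let $q_x:=\sum\psi(x)\psi$, where the sum runs over those members of a real orthonormal eigenbasis of $H_x$ for which $|\psi(x)|\ge e^{-\gamma_0n/4}$. Outside this event, let $q_x:=0$. The remainder $r_x:=\delta_x-q_x$ is supported by $\Lambda_x$, and
$$\E\|r_x\|^2\le(2M+1)e^{-\gamma_0n/2}+Ce^{-cn}\le Ct^{-c}.$$
By \eqref{eq:Lbounds} and \eqref{eq:scales}, the eigenfunctions occurring in $q_x$ satisfy $|\psi(x\pm M)|\le t^{-4}$. Hence, for all $s\in\R$, the vector $(H-H_x)e^{isH_x}q_x$ is supported by the two sites $x\pm(M+1)$ and has entries at most $t^{-3}$.

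Let $f$ be a finitely supported unit vector. Duhamel's formula gives
$$\Big\|\sum_xf(x)\big(e^{itH}-e^{itH_x}\big)q_x\Big\|\le\int_0^t\Big\|\sum_xf(x)(H-H_x)e^{isH_x}q_x\Big\|\,\diff s\le2t^{-2}.$$
Consequently,
$$e^{itH}f=\sum_xf(x)e^{itH_x}\delta_x-\sum_xf(x)e^{itH_x}r_x+e^{itH}\sum_xf(x)r_x+O(t^{-2}).$$
Take expectations. The first sum has norm at most $C\sqrt M\,t^{-c}$, by Proposition \ref{prop:key} and \eqref{eq:overlap} applied to $v_x=\E(e^{itH_x}\delta_x)$. The next two terms obey the same bound, by \eqref{eq:overlap} and the estimate for $\E\|r_x\|^2$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dos}]
Conditionally on $(W_x)$, Theorem \ref{thm:A} applies with constants that do not depend on $(W_x)$. This gives (1). By the criterion of Davenport--Erd\H os--LeVeque \cite{DEL}, a measure with power Fourier decay gives zero mass to the set $Y$ of real numbers that fail to be normal in some base. So $\E\lp\delta_x,\mathbf 1_Y(H)\delta_x\rp=\oN(Y)=0$ for all $x$. Thus $\mathbf 1_Y(H)=0$ almost surely, which implies (2).
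\end{proof}

\subsection{The proof of Proposition \ref{prop:key}}\label{subsec:key}

We will use the following consequence of the spectral theorem. For $\varphi$ Lipschitz on $\R$, $E\in\R$ and $\Psi\in\ell^2(\Lambda)$,
\begin{equation}\label{eq:quasi}
\|\varphi(H_\Lambda)\Psi-\varphi(E)\Psi\|\le{\rm Lip}(\varphi)\,\|(H_\Lambda-E)\Psi\|.
\end{equation}

\noindent\textbf{Step 1. Choice of the cut.} By \eqref{eq:equi}, we can choose finitely many Lipschitz functions $\chi:\R\to[0,1]$, independent of $t$, with supports in $J$ and with sum equal to $1$ on $\Sigma$, such that
$$|L_I(E)-L_I(E')|\le0.005\log t\qquad\text{for }I\subset\Lambda\text{ and }E,E'\in\supp(\chi).$$
It is enough to bound $\E(e^{itH_\Lambda}\chi(H_\Lambda)\delta_0)$ for one such $\chi$.

Fix $E_\chi\in\supp(\chi)$ and let $N$ be the least positive integer such that $L_{[1,N]}(E_\chi)\ge0.4\log t$. This integer is not random. By \eqref{eq:Lbounds},
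\begin{equation}\label{eq:N}
3n\le\frac{0.4\log t}{\gamma_1}\le N\le\frac{\log t}{\gamma_0},\qquad M-N\ge\frac{4\log t}{\gamma_0},
\end{equation}
and by construction
\begin{equation}\label{eq:LN}
|L_{[1,N]}(E)-0.4\log t|\le0.01\log t\qquad\text{for }E\in\supp(\chi).
\end{equation}

Let $H^0:=H_{[-M,N]}$ and let $\oF$ be the $\sigma$-algebra generated by the $V_x$ with $x\le N$. The event of Proposition \ref{prop:eigen} for $H^0$ belongs to $\oF$, and its complement has probability at most $Ct^{-c}$. From now on, we condition on $\oF$ and assume that this event holds.

Let $(E_j,\psi_j)$ be the eigenvalues and a real orthonormal eigenbasis of $H^0$. We extend the $\psi_j$ by zero to $\Lambda$. Let $\mathcal G$ be the set of indices with $|\psi_j(0)|\ge e^{-\gamma_0n/4}$. Then
$$\Big\|\delta_0-\sum_{j\in\mathcal G}\psi_j(0)\psi_j\Big\|\le\sqrt{2M+1}\,e^{-\gamma_0n/4}.$$
For $j\in\mathcal G$, Proposition \ref{prop:eigen}-(1), \eqref{eq:scales} and \eqref{eq:N} give
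$$\|(H_\Lambda-E_j)\psi_j\|=|\psi_j(N)|\le Ce^{-\gamma_0N+C_*n}\le Ct^{-0.39\gamma_0/\gamma_1}.$$
Applying \eqref{eq:quasi} to $\chi$, we obtain
$$e^{itH_\Lambda}\chi(H_\Lambda)\delta_0=\sum_{j\in\mathcal G}\chi(E_j)\psi_j(0)\,e^{itH_\Lambda}\psi_j+O(t^{-c}).$$
This sum has at most $2M+1$ terms. So it remains to prove that
\begin{equation}\label{eq:goal}
\big\|\E\big(e^{itH_\Lambda}\psi_j\,\big|\,\oF\big)\big\|\le Ct^{-c}\qquad\text{for }j\in\mathcal G\text{ with }E_j\in\supp(\chi).
\end{equation}

\noindent\textbf{Step 2. The data to the left of the cut.} Fix such an index $j$ and write $E:=E_j$, $\psi:=\psi_j$ and $a:=\psi(N)$. By Proposition \ref{prop:eigen}-(1) and \eqref{eq:LN},
\begin{equation}\label{eq:a}
t^{-0.42}\le|a|\le t^{-0.38}.
\end{equation}
Define
$$\phi:=\sum_{l\ne j}\frac{\psi_l(N)}{E-E_l}\,\psi_l\qquad\text{and}\qquad R:=\phi(N).$$
By Proposition \ref{prop:eigen}-(2), we have
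\begin{equation}\label{eq:phi}
(E-H^0)\phi=\delta_N-a\psi\qquad\text{and}\qquad|R|\le\|\phi\|\le t^{0.01}.
\end{equation}
All of $E,\psi,a,\phi,R$ are $\oF$-measurable.

\medskip

\noindent\textbf{Step 3. The data to the right of the cut.} Let $T:=g_{N+1}(E)\cdots g_M(E)$. Conditionally on $\oF$, this is a $\oK$-product of length $M-N$, and $L(T)=L_{[N+1,M]}(E)$. Consider the $\oF$-measurable orthonormal basis
$$w:=\frac{(1,-R)}{\sqrt{1+R^2}},\qquad w':=\frac{(R,1)}{\sqrt{1+R^2}}.$$
By \eqref{eq:det},
$$D:=P_{[N+1,M]}(E)-R\,P_{[N+2,M]}(E)=\sqrt{1+R^2}\;\lp w,Te_1\rp.$$
We apply Proposition \ref{prop:LD} to $T$, and Lemma \ref{lem:upper} together with \eqref{eq:add} to the interval $[N+1,M]$. They give an event $\Omega$, of conditional probability at least $1-Ct^{-c}$, on which
$$|D|\ge e^{L(T)}t^{-0.005}\qquad\text{and}\qquad|P_{[x+1,M]}(E)|\le e^{L(T)}t^{0.005}\quad\text{for }N\le x\le M.$$
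On $\Omega$, define
$$u(x):=P_{[x+1,M]}(E)/D\quad\text{for }N\le x\le M,\qquad u(M+1):=0,\qquad X:=u(N+1).$$
Then
\begin{equation}\label{eq:u}
|u(x)|\le t^{0.01},\qquad u(N)=1+RX,
\end{equation}
and $u(x-1)+u(x+1)=(E-V_x)u(x)$ for $N<x\le M$. Let $Z$ be the affine coordinate attached to $(w,w')$. Since $e_2=(w'-Rw)/\sqrt{1+R^2}$, we also have
\begin{equation}\label{eq:X}
X=\frac{\lp e_2,Te_1\rp}{D}=\frac{Z(Te_1)-R}{1+R^2}.
\end{equation}

\noindent\textbf{Step 4. The perturbed eigenvalue.} On $\Omega$, define $\Psi\in\ell^2(\Lambda)$ by
$$\Psi:=\psi+aX\phi\quad\text{on }[-M,N],\qquad\Psi:=au\quad\text{on }[N+1,M].$$
By \eqref{eq:u}, $\Psi(N)=a(1+RX)=au(N)$. Hence $(H_\Lambda-E)\Psi$ vanishes on $[N+1,M]$. On $[-M,N]$, using \eqref{eq:phi} and $\Psi(N+1)=aX$, we find
$$(H_\Lambda-E)\Psi=-aX(\delta_N-a\psi)+aX\delta_N=a^2X\psi.$$
Therefore
$$(H_\Lambda-E-a^2X)\Psi=-a^2X(\Psi-\psi).$$
By \eqref{eq:a}, \eqref{eq:phi} and \eqref{eq:u},
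$$\|\Psi-\psi\|\le|a|\big(t^{0.02}+\sqrt M\,t^{0.01}\big)\le t^{-0.35}.$$
It follows that
$$\|(H_\Lambda-E-a^2X)\Psi\|\le t^{-0.76+0.01-0.35}=t^{-1.1}.$$
We apply \eqref{eq:quasi} to the function $s\mapsto e^{its}$, whose Lipschitz constant is $t$, and conclude that
\begin{equation}\label{eq:phase}
e^{itH_\Lambda}\psi=e^{itE}\,e^{ita^2X}\,\psi+O(t^{-0.1})\qquad\text{on }\Omega.
\end{equation}

\noindent\textbf{Step 5. Averaging.} Put $\xi:=ta^2/(1+R^2)$. This number is $\oF$-measurable, and \eqref{eq:a} and \eqref{eq:phi} give $t^{0.14}/2\le\xi\le t$. By \eqref{eq:X}, we have $ta^2X=\xi Z(Te_1)-\xi R$. So \eqref{eq:phase} implies that
$$\big\|\E\big(e^{itH_\Lambda}\psi\,\big|\,\oF\big)\big\|\le\big|\E\big(e^{i\xi Z(Te_1)}\,\big|\,\oF\big)\big|+Ct^{-c}.$$
By \eqref{eq:N}, the length of $T$ is at least $K_0\log\xi$, where $K_0=2/\gamma_0$ is the constant obtained in Section \ref{sec:furst}. Theorem \ref{thm:B} bounds the first term on the right by $C\xi^{-\beta_1}\le Ct^{-0.14\beta_1}$. This proves \eqref{eq:goal}, and the proof of Proposition \ref{prop:key} is complete. \qed

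\subsection{Heavy-tailed potentials}

We end with the example announced in the introduction.

\begin{proposition}\label{prop:heavy}
There is an unbounded i.i.d.\ potential whose density of states satisfies $\limsup_{t\to\infty}|\widehat\oN(t)|=1$.
\end{proposition}

\begin{proof}
We let $\bP(V_0=\lambda_k)=2^{-k}$ for $k\ge1$, and choose $0=\lambda_1<\lambda_2<\cdots$ inductively. Suppose that $\lambda_1,\dots,\lambda_k$ are given. There are finitely many operators $H_I$ with $I\subset[-4^k,4^k]$ and with potential taking values in $\{\lambda_1,\dots,\lambda_k\}$. Dirichlet's approximation theorem gives $t_k\ge k$ such that $\|e^{it_kH_I}-{\rm Id}\|\le1/k$ for all of them.

With probability tending to one as $k\to\infty$, we have $V_0\le\lambda_k$, and the maximal interval $I=[a,b]$ around $0$ on which $V\le\lambda_k$ is contained in $[-4^k,4^k]$. Assume that this is the case, and let $\psi$ be a normalized eigenfunction of $H_I$ with eigenvalue $E$. Extend it to a vector $\Psi$ by
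$$\Psi(a-1):=\frac{\psi(a)}{E-V_{a-1}},\qquad\Psi(b+1):=\frac{\psi(b)}{E-V_{b+1}},$$
and by zero elsewhere. If $\lambda_{k+1}>\lambda_k+2$, then $\|\Psi-\psi\|$ and $\|(H-E)\Psi\|$ are at most $4/(\lambda_{k+1}-\lambda_k-2)$. We expand $\delta_0$ in the eigenfunctions of $H_I$ and use \eqref{eq:quasi} for $H$. This shows that $\|e^{it_kH}\delta_0-e^{it_kH_I}\delta_0\|\le1/k$ once $\lambda_{k+1}$ is large enough, whatever the later values $\lambda_{k+2},\lambda_{k+3},\dots$ are. With this choice, $\widehat\oN(t_k)\to1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bourgain10} J. Bourgain. The discretized sum-product and projection theorems. \textit{J. Anal. Math.} 112 (2010), 193--236.

\bibitem{bourgain12} J. Bourgain. On the Furstenberg measure and density of states for the Anderson--Bernoulli model at small disorder. \textit{J. Anal. Math.} 117 (2012), 273--295.

\bibitem{bourgain14} J. Bourgain. An application of group expansion to the Anderson--Bernoulli model. \textit{Geom. Funct. Anal.} 24 (2014), 49--62.

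\bibitem{BD} J. Bourgain and S. Dyatlov. Fourier dimension and spectral gaps for hyperbolic surfaces. \textit{Geom. Funct. Anal.} 27 (2017), 744--771.

\bibitem{CK} M. Campanino and A. Klein. A supersymmetric transfer matrix and differentiability of the density of states in the one-dimensional Anderson model. \textit{Comm. Math. Phys.} 104 (1986), 227--241.

\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli. Anderson localization for Bernoulli and other singular potentials. \textit{Comm. Math. Phys.} 108 (1987), 41--66.

\bibitem{DEL} H. Davenport, P. Erd\H os and W. J. LeVeque. On Weyl's criterion for uniform distribution. \textit{Michigan Math. J.} 10 (1963), 311--314.

\bibitem{DKW} T.-C. Dinh, L. Kaufmann and H. Wu. Decay of Fourier coefficients for Furstenberg measures. arXiv:2108.06006.

\bibitem{GK1} A. Gorodetski and V. Kleptsyn. Non-stationary version of Furstenberg theorem on random matrix products. \textit{J. Assoc. Math. Res.} 4 (2026).

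\bibitem{GK2} A. Gorodetski and V. Kleptsyn. Non-stationary Anderson localization. \textit{Commun. Am. Math. Soc.} 5 (2025).

\bibitem{GKM} A. Gorodetski, V. Kleptsyn and G. Monakov. H\"older regularity of stationary measures. Preprint, 2022.

\bibitem{han} Y. Han. Poisson statistics for one-dimensional Anderson--Bernoulli Schr\"odinger operators. arXiv:2610.21268.

\bibitem{JZ} S. Jitomirskaya and X. Zhu. Large deviations of the Lyapunov exponent and localization for the 1D Anderson model. \textit{Comm. Math. Phys.} 370 (2019), 311--324.

\bibitem{KS} W. Kirsch and B. Simon. Universal lower bounds on eigenvalue splittings for one dimensional Schr\"odinger operators. \textit{Comm. Math. Phys.} 97 (1985), 453--460.

\bibitem{leclerc} G. Leclerc. Fourier decay of equilibrium states and the Fibonacci Hamiltonian. Preprint, 2025.

\bibitem{lepage} \'E. Le Page. R\'epartition d'\'etat d'un op\'erateur de Schr\"odinger al\'eatoire. Distribution empirique des valeurs propres d'une matrice de Jacobi. In \textit{Probability measures on groups VII}, Lecture Notes in Math. 1064, Springer, 1984.

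\bibitem{li1} J. Li. Decrease of Fourier coefficients of stationary measures. \textit{Math. Ann.} 372 (2018), 1189--1238.

\bibitem{li2} J. Li. Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem{MM} F. Martinelli and L. Micheli. On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy. \textit{J. Stat. Phys.} 48 (1987), 1--18.

\bibitem{sahlsten} T. Sahlsten. Fourier transforms and iterated function systems. arXiv:2311.00585.

\bibitem{SVW} C. Shubin, R. Vakilian and T. Wolff. Some harmonic analysis questions suggested by Anderson--Bernoulli models. \textit{Geom. Funct. Anal.} 8 (1998), 932--964.

\bibitem{ST} B. Simon and M. Taylor. Harmonic analysis on $\SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model. \textit{Comm. Math. Phys.} 101 (1985), 1--19.

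\end{thebibliography}

\end{document}
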